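\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\enspace}

\title{Maximum Euclidean Matching in the Plane in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Maximum Euclidean matching asks to pair up $n$ points in the plane so that the
total length of the pairs is as large as possible. The underlying graph is
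complete and non-bipartite, and general matching algorithms take $O(n^3)$ time
to solve the problem exactly.

We prove a min--max theorem for this problem. Under every norm on the plane,
the maximum weight of a perfect matching equals the minimum total radius of
pairwise intersecting disks centered at the points. Thus Edmonds' odd-set
constraints are never needed. We then show that the $n^2$ slacks of any such
family of Euclidean disks are represented, up to a constant factor and a small
additive error, by a directed network of nearly linear size.

Together with a minimum-cost flow algorithm, these results give a
deterministic $(1-\varepsilon)$-approximation in
$n^{1+o(1)}\log^{O(1)}(2/\varepsilon)$ time. They also give an exact
almost-linear time algorithm for random and randomly perturbed inputs, correct
with high probability, and an exact $O(n^{3/2}\log n)$-time real-RAM algorithm
for polynomially bounded integer points in general position.
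\end{abstract}

\section{Introduction}

We consider a classical pairing problem. The input is a sequence
$p_1,\ldots,p_n$ of points in $\R^2$, not necessarily distinct, where $n$ is
even. The goal is a perfect matching $M$ of $[n]$ maximizing
\[
  w(M)=\sum_{ij\in M}\|p_i-p_j\|.
\]
Under the rectilinear norm, Tamir and Mitchell~\cite{TM98} solve this problem
in linear time. Their algorithm rests on a duality: the optimum equals the
total distance from the points to a median. Under the Euclidean norm this
duality fails, by a factor of up to $2/\sqrt3$~\cite{FM00}. Work on large
Euclidean instances has concentrated on heuristics and computational
methods~\cite{Avis83,FMRT02,SA26,BGH26}.

The available worst-case bounds are far from linear. On the complete graph,
the blossom algorithm~\cite{Edmonds65,Gabow90} takes $O(n^3)$ time. For
relative error $\varepsilon$, scaling~\cite{GT91,DPS18} takes
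$O(n^{5/2}\log(n/\varepsilon))$ time, and the algorithm of Duan and
Pettie~\cite{DP14} takes $O(n^2\varepsilon^{-1}\log\varepsilon^{-1})$ time. One
can avoid listing all pairs by replacing the unit circle with a polygon, as is
done for the maximum traveling salesman problem~\cite{BFJTWW03}. That polygon
needs $\Theta(\varepsilon^{-1/2})$ sides, so the saving disappears at
inverse-polynomial accuracy. To our knowledge, no earlier algorithm is both
subquadratic in $n$ and polylogarithmic in $1/\varepsilon$.

We give an algorithm that is almost linear in $n$ and polylogarithmic in
$1/\varepsilon$. It has two ingredients. First, a parity argument reduces the
problem, without loss, to a bipartite assignment problem. Second, we solve the
assignment problem through a short sequence of sparse flow instances. The
output consists of $n/2$ pairs, so the exponent of $n$ is best possible.
Appendices~\ref{sec:random} and~\ref{sec:integer} derive exact algorithms for
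two classes of inputs.

\subsection{Our Results}

Write $d_{ij}=\|p_i-p_j\|$, and let $\OPT$ be the maximum weight of a perfect
matching. Our structural result identifies the geometric dual of the problem.

\begin{definition}\label{def:feasible}
A radius vector $r\in\R^n$ is \emph{feasible} if the \emph{slack}
\[
  s_{ij}=r_i+r_j-d_{ij}
\]
is nonnegative for all $i,j\in[n]$, including $i=j$. Equivalently, $r\ge0$ and
the closed disks with centers $p_i$ and radii $r_i$ intersect pairwise.
\end{definition}

\begin{theorem}[Min--max theorem for planar norms]\label{thm:minmax}
For every norm on $\R^2$ and every even number of points,
\[
  \OPT=\min\Bigl\{\sum_{i=1}^n r_i : r\text{ is feasible}\Bigr\}.
\]
\end{theorem}

\begin{remark}[Dependence on the dimension]
The theorem is false in Euclidean $\R^4$. Inscribe equilateral triangles in the
unit circles of two orthogonal coordinate planes. Every feasible vector has sum
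at least $3\sqrt3$, whereas $\OPT=2\sqrt3+\sqrt2$.
\end{remark}

The remaining results concern the Euclidean norm.

\begin{theorem}[Maximum Euclidean matching in almost-linear time]\label{thm:main}
Let $0<\varepsilon<1$. A deterministic algorithm computes, in
$n^{1+o(1)}\log^{O(1)}(2/\varepsilon)$ time, a perfect matching $M$ and a
feasible radius vector $r$ such that
\[
  w(M)\ \ge\ (1-\varepsilon)\sum_{i=1}^n r_i\ \ge\ (1-\varepsilon)\,\OPT .
\]
\end{theorem}

Inverse-polynomial accuracy is enough to find the optimum itself in the
following two settings. Points are in \emph{general position} if they are
distinct and no three are collinear.

\begin{corollary}[Exact algorithm for random inputs]\label{cor:random}
Suppose that the points are drawn independently from $[0,1]^2$, each from its
own density, and that all densities are at most $\phi=n^{O(1)}$. For every
fixed $c>0$, an algorithm running in $n^{1+o(1)}$ time returns a maximum-weight
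perfect matching with probability at least $1-n^{-c}$.
\end{corollary}

\begin{corollary}[Exact algorithm for integer inputs]\label{cor:integer}
Suppose that the points are in general position and have integer coordinates of
absolute value $n^{O(1)}$. Then a maximum-weight perfect matching can be
computed deterministically in $O(n^{3/2}\log n)$ time on a real RAM.
\end{corollary}

The main technical step behind Theorem~\ref{thm:main} is a compression of the
slack matrix. Put $D=2\max_i d_{1i}$.

\begin{theorem}[Sparse network for the slacks]\label{thm:network}
Let $r$ be feasible, let $0<\eta\le D$, and let
$L=\lceil\log_2(4nD/\eta)\rceil$. In $O(nL^5)$ time one can construct an acyclic
network with nonnegative arc costs, sources $u_1,\ldots,u_n$, and sinks
$v_1,\ldots,v_n$, with the following properties.
\begin{enumerate}[label=(\roman*)]
  \item It has $O(nL^3)$ vertices and arcs, and every source--sink path has
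  three arcs.
  \item Every path from $u_i$ to $v_j$ costs at least $s_{ij}$.
  \item For all $i,j\in[n]$, some path from $u_i$ to $v_j$ costs at most
  $45s_{ij}+4\eta$.
\end{enumerate}
\end{theorem}

\subsection{Technical Overview}

\paragraph{Odd cycles.}
The assignment relaxation asks for a longest cover of the points by disjoint
cycles. An even cycle splits into two matchings, so only odd cycles cause
trouble. A count modulo two shows that any two odd polygons have a pair of
edges that are opposite sides of a convex quadrilateral. The diagonals of this
quadrilateral have no more total slack than the two sides. One diagonal
therefore joins the two cycles cheaply; see Section~\ref{sec:odd}.

\paragraph{Slack as a function of direction.}
The length $d_{ij}$ is the largest projection of $p_i-p_j$ onto a unit vector.
For a fixed direction, the projected slack is a term depending on $i$ plus a
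term depending on $j$. A single network vertex can therefore serve all pairs in
that direction. Equally spaced directions give the warm-up of
Section~\ref{sec:warmup}, whose size is polynomial in the inverse error.

\paragraph{Two rounds of anchors.}
To remove this dependence, we record for each point and direction the least
projected slack over all partners. These functions are nonnegative, and the
difference of any two is a quadratic polynomial divided by $1+t^2$. If two of
them are small in the same two separated intervals, and each is also small
somewhere far away, then they nearly agree on those intervals. Two rounds of
dyadic decomposition around minimizers put each point into $O(L^2)$ groups of
this kind, and each group is replaced by one representative. This is carried
out in Section~\ref{sec:network}.

\paragraph{The flow iteration.}
A minimum-cost flow in the network gives a new cycle cover. Its potentials,
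scaled down by a constant, give a feasible change of the radii. The duality gap
shrinks by a constant factor, so $O(\log(n/\varepsilon))$ rounds suffice; see
Section~\ref{sec:flow}.

\subsection{Related Work}

\paragraph{Long Matchings and Tours.}
Avis~\cite{Avis83} surveys early heuristics for weighted matching. Fekete,
Meijer, Rohe, and Tietze~\cite{FMRT02} use the Fermat--Weber problem to obtain
nearly-linear time heuristics and upper bounds for maximum Euclidean matching.
More recently, Stan\v{e}k and Arustamyan~\cite{SA26} proposed a practical
$O(n\log n)$-time method, and Baumann, Goldschmidt, and Hochbaum~\cite{BGH26}
studied the solution of large instances. Barvinok et al.~\cite{BFJTWW03} solve
the maximum traveling salesman problem for polyhedral norms by routing edges
through the facet directions of the unit ball. Our use of directions as network
vertices follows theirs.

\paragraph{Parallel Edges and Odd Cycles.}
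Two segments that are opposite sides of a convex quadrilateral are called
\emph{parallel} in geometric graph theory. Graphs without such a pair were
studied by Valtr~\cite{Valtr98} and Pinchasi~\cite{Pinchasi08}. Our parity count
is akin to the one that excludes two disjoint odd cycles from a
thrackle~\cite{LPS97}. Rounding a fractional solution by joining its odd cycles
in pairs goes back to Fulkerson, Hoffman, and McAndrew~\cite{FHM65}.

\paragraph{Minimum-weight Geometric Matching.}
Varadarajan~\cite{Var98} computes a minimum-weight Euclidean perfect matching in
the plane in $O(n^{3/2}\log^5n)$ time. For bipartite minimization on integer
points, Sharathkumar~\cite{Sha13} extracts a planar graph of candidate edges
from a very accurate dual solution. Corollary~\ref{cor:integer} follows that
plan. It needs a different proof of planarity, since long edges typically cross.

\paragraph{Minimum-cost Flow.}
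We use the deterministic version~\cite{vdB23} of the almost-linear time flow
algorithm of Chen et al.~\cite{CKL22}. Reaching high accuracy by repeatedly
solving a residual problem crudely is a familiar principle. It underlies cost
scaling~\cite{GT91} and the boosting frameworks for transshipment of
Sherman~\cite{Sherman17} and Zuzic~\cite{Zuzic23}.

\section{Preliminaries}\label{sec:prelim}

The norm is Euclidean unless we say otherwise. The triangle inequality gives
$d_{ij}\le D$ for all $i,j$. Every pair extends to a perfect matching, so
$\OPT\ge D/2$. We assume $D>0$, as otherwise every perfect matching is optimal.

\paragraph{Computational Model.}
Geometric computations take place on a real RAM with arithmetic, square roots,
and comparisons. The flow computations involve only integers that are
polynomially bounded in the size of the network. We round a real number only
when the result is such an integer, which binary search finds without a floor
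operation.

\subsection{Cycle Covers and Their Gap}

For a permutation $\pi$ of $[n]$, with fixed points allowed, let
$w(\pi)=\sum_i d_{i\pi(i)}$ and $s(\pi)=\sum_i s_{i\pi(i)}$. We call $s(\pi)$ the
\emph{gap} of the pair $(r,\pi)$. Similarly, $s(M)$ and $s(C)$ denote the total
slack of a matching $M$ and of a cycle $C$ of $\pi$. For a perfect matching $M$,
\begin{equation}\label{eq:gap}
  w(M)=\sum_i r_i-s(M),\qquad w(\pi)=2\sum_i r_i-s(\pi).
\end{equation}
In particular, $\sum_i r_i\ge\OPT$ for every feasible $r$.

\subsection{Two Algorithmic Tools}

The first tool is point location~\cite{EGS86} in the farthest-site Voronoi
diagram of disks~\cite{Rap89}.

\begin{lemma}[Weighted farthest neighbors]\label{lem:farthest}
A set of $m$ points $p_j\in\R^2$ with real weights $\omega_j$ can be preprocessed
in $O(m\log m)$ time so that, for any $x\in\R^2$, an index maximizing
$\|x-p_j\|+\omega_j$ is found in $O(\log m)$ time.
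\end{lemma}

Adding a constant to all weights does not change the answer, so their signs are
irrelevant. With $\omega_j=-r_j$ and $x=p_i$, the query returns a stored index
$j$ of least slack $s_{ij}$.

The second tool is the theorem of van den Brand et al.~\cite{vdB23}: in a
directed graph with $m$ arcs and polynomially bounded integer demands, costs,
and capacities, an exact integral minimum-cost flow can be computed
deterministically in $m^{1+o(1)}$ time. We use it in the following form.

\begin{lemma}[Flows and potentials]\label{lem:mcf}
Consider an acyclic uncapacitated network with $m$ arcs, polynomially bounded
integer costs $c$, unit supplies at $u_1,\ldots,u_n$, and unit demands at
$v_1,\ldots,v_n$. If a feasible flow exists, then in $m^{1+o(1)}$ time one can
find an integral optimal flow, of cost $V$ say, and potentials $\varphi$ with
\[
  \varphi(y)-\varphi(x)\le c(x,y)\ \text{ for every arc }(x,y),
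  \qquad
  \sum_i\bigl(\varphi(v_i)-\varphi(u_i)\bigr)=V.
\]
\end{lemma}

\begin{proof}
Compute an optimal flow with all capacities equal to $n+1$. No arc is saturated,
and the residual graph has no negative cycle. Add a root with a zero-cost arc to
every vertex, and let $\varphi$ be the residual distance from the root. The
inequalities hold, with equality on arcs that carry flow. Summing over the flow
gives the value $V$.

To compute $\varphi$, solve a second flow problem that sends one unit from the
root to every vertex of the residual graph, with capacities equal to the total
demand. Its optimal cost is the sum of the distances, so every arc it uses is
tight for $\varphi$. These arcs reach every vertex from the root, and a traversal
recovers $\varphi$.
\end{proof}

\section{Removing Odd Cycles}\label{sec:odd}

This section converts a cycle cover into a perfect matching of comparable slack.
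Apart from the running time and the strictness claim below, everything in it
holds for any norm on $\R^2$. A fixed point $a$ of a permutation is an odd cycle
with the single edge $aa$.

\begin{lemma}[Exchange between odd cycles]\label{lem:exchange}
Let $C$ and $C'$ be distinct odd cycles of a permutation. There are edges $ab$ of
$C$ and $a'b'$ of $C'$, with their endpoints suitably ordered, such that
\[
  d_{aa'}+d_{bb'}\ \ge\ d_{ab}+d_{a'b'}.
\]
For the Euclidean norm and points in general position, the inequality can be
taken strict.
\end{lemma}

\begin{proof}
If one cycle is a fixed point, both claims follow from the triangle inequality.
Otherwise, both cycles have length at least three. There are finitely many
choices of edges, so by continuity we may assume general position.

For edges $e$ of $C$ and $e'$ of $C'$, let $X(e,e')=1$ if the line through $e$
separates the endpoints of $e'$. Let $Y(e,e')=1$ if the line through $e'$
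separates the endpoints of $e$. Otherwise these quantities are zero. A line
crosses a closed polygon an even number of times, so $\sum X$ and $\sum Y$ are
even. The product $XY$ equals one exactly when the two segments cross. Two
closed polygons cross an even number of times, so $\sum XY$ is even too. Hence
\[
  \sum_{e,e'}(1-X)(1-Y)\equiv|C|\,|C'|\equiv1\pmod 2 .
\]
Thus some pair has $X=Y=0$. Both of its segments are edges of the convex hull of
their four endpoints, so they are opposite sides of a convex quadrilateral. Name
the endpoints so that $aa'$ and $bb'$ are the diagonals. The triangle inequality
at the crossing point of the diagonals gives the claim, strictly in the
Euclidean case.
\end{proof}

The exchange supplies an edge of small slack between any two odd cycles. It
therefore does not matter how the odd cycles are paired.

\begin{lemma}[Rounding a cycle cover]\label{lem:round}
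For every feasible $r$ and every permutation $\pi$, there is a perfect matching
$M$ with $s(M)\le\frac32s(\pi)$. For the Euclidean norm it can be computed in
$O(n\log n)$ time.
\end{lemma}

\begin{proof}
From each even cycle, take every second edge. Since $n$ is even, the number of
odd cycles is even. Pair them arbitrarily. For a pair $C,C'$, choose $i\in C$ and
$j\in C'$ minimizing $s_{ij}$. The radii contribute equally to
$s_{aa'}+s_{bb'}$ and to $s_{ab}+s_{a'b'}$, so Lemma~\ref{lem:exchange} gives
\[
  2s_{ij}\le s_{aa'}+s_{bb'}\le s_{ab}+s_{a'b'}\le s(C)+s(C').
\]
Add $ij$ to $M$. Each of $C-i$ and $C'-j$ is a path with an even number of
vertices, possibly zero, and we match it along its own edges. The slack used on
$C\cup C'$ is at most $\frac32(s(C)+s(C'))$.

To find $ij$, build the structure of Lemma~\ref{lem:farthest} on $C'$ and query it
with each point of $C$. The cycles are disjoint, so the total time is
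$O(n\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minmax}]
Let $\pi$ maximize $w(\pi)$. By duality for the assignment problem, there are
$x,y\in\R^n$ with $x_i+y_j\ge d_{ij}$ for all $i,j$ and $\sum_i(x_i+y_i)=w(\pi)$.
Since $d$ is symmetric, $r=(x+y)/2$ is feasible, and $s(\pi)=0$ by
\eqref{eq:gap}. Lemma~\ref{lem:round} gives a perfect matching of slack zero,
whose weight is $\sum_i r_i$. The reverse inequality was noted after
\eqref{eq:gap}.
\end{proof}

\section{A Warm-Up: Equally Spaced Directions}\label{sec:warmup}

We first describe a simple network that is too large but shows the role of
directions. For a unit vector $\theta$,
\[
  \bigl(r_i-\ip{p_i}{\theta}\bigr)+\bigl(r_j+\ip{p_j}{\theta}\bigr)\ \ge\ s_{ij},
\]
with equality when $p_i-p_j$ is a nonnegative multiple of $\theta$.

Take $K$ equally spaced unit vectors and create a vertex for each. Give the arc
from $u_i$ to $\theta$ the cost $r_i-\ip{p_i}{\theta}$, and the arc from $\theta$
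to $v_j$ the cost $r_j+\ip{p_j}{\theta}$. The cheapest path from $u_i$ to $v_j$
exceeds $s_{ij}$ by at most $D(1-\cos(\pi/K))=O(D/K^2)$. Additive error $\eta$
thus requires $O(n\sqrt{D/\eta})$ arcs.

This network approximates every slack to within $\eta$, which is more than we
need. A constant factor is enough for the large slacks, and the next section
exploits that freedom.

\section{A Sparse Network by Two Rounds of Anchors}\label{sec:network}

Fix a feasible $r$, and let $\eta$ and $L$ be as in Theorem~\ref{thm:network}. We
define the groups, prove that the members of a group nearly agree, and show how
to compute them. We then assemble the network.

\subsection{The Directional Slack Functions}

Parametrize a closed half of the unit circle by
\[
  e(t)=\frac{(1-t^2,\ 2t)}{1+t^2},\qquad t\in[-1,1].
\]
Define
\[
  f_i^+(t)=r_i-\ip{p_i}{e(t)},\qquad
  f_j^-(t)=r_j+\ip{p_j}{e(t)},\qquad
  F_{ij}=f_i^++f_j^-,
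\]
and
\[
  g_i^+=\min_{j\in[n]}F_{ij},\qquad g_j^-=\min_{i\in[n]}F_{ij}.
\]

\begin{lemma}[Basic properties]\label{lem:basic}
The following hold for all $i,j,k\in[n]$ and each sign $\sigma\in\{+,-\}$.
\begin{enumerate}[label=(\roman*)]
  \item $F_{ij}(t)\ge s_{ij}$ for all $t$. At least one of $F_{ij}$ and $F_{ji}$
  attains the value $s_{ij}$.
  \item $g_i^\sigma$ is nonnegative and $2D$-Lipschitz.
  \item $g_i^\sigma-g_k^\sigma=f_i^\sigma-f_k^\sigma$, and this function times
  $1+t^2$ is a polynomial of degree at most two.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $F_{ij}(t)=r_i+r_j-\ip{p_i-p_j}{e(t)}$. One of $\pm(p_i-p_j)$ is a
nonnegative multiple of some $e(t)$, which gives (i). Part (ii) follows from (i),
$d_{ij}\le D$, and $\|e'(t)\|\le2$. For (iii), note that
$g_i^+=f_i^++\min_jf_j^-$ and that the last term does not depend on $i$. The other
sign is symmetric, and the degree bound is immediate from the formula for $e$.
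\end{proof}

\subsection{Cells and Groups}

The \emph{dyadic intervals} of level $\ell$ are the $2^\ell$ closed intervals
obtained by halving $[-1,1]$ repeatedly, $\ell$ times. We use the levels
$0,\ldots,L$, and call the intervals of level $L$ \emph{leaves}. The length of
$J$ is written $|J|$.

\begin{definition}[Cells around an anchor]\label{def:cells}
Let $I$ be a dyadic interval and let $\alpha\in I$. Fix a leaf in $I$ containing
$\alpha$. For a dyadic interval $J\subseteq I$, let $J'$ be the interval of the
same level that contains this leaf, and write $J=J'+o|J|$ for an integer $o$. Call
$J$ \emph{near} if $|o|\le1$. The \emph{cells of $I$ around $\alpha$} are:
\begin{enumerate}[label=(\roman*)]
  \item the near leaves, which have \emph{type} $0$;
  \item the intervals that are not near but have a near parent. Such a cell has
  \emph{type} $o\in\{\pm2,\pm3\}$.
\end{enumerate}
\end{definition}

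The interval $I$ is near, and the parent of every other near interval is near.
Hence each leaf of $I$ lies in exactly one cell. There are $O(1)$ cells on each
level. A cell $J$ of nonzero type has distance at least $|J|$ from $\alpha$ and
satisfies $|I|\ge4|J|$.

For each function $g=g_i^\sigma$ we apply this decomposition twice, as shown in
Algorithm~\ref{alg:cells}. The procedure keeps $O(L^2)$ cells, and every leaf lies
in exactly one of them.

\begin{algorithm}[t]
\caption{The cells kept for one function $g$}\label{alg:cells}
\begin{algorithmic}[1]
\State Let $\alpha$ minimize $g$ on $[-1,1]$
\For{each cell $I$ of $[-1,1]$ around $\alpha$}
  \If{$I$ has type $0$}
    \State Keep $I$, with type $0$
  \Else
    \State Let $\beta$ minimize $g$ on $I$
    \State Keep every cell of $I$ around $\beta$, with its type in this second decomposition
  \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

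\begin{definition}[Groups]\label{def:groups}
The \emph{group} $X=(\sigma,J,o)$ consists of the indices $i$ for which
$g_i^\sigma$ keeps the cell $J$ with type $o$. Only nonempty groups are
considered. We write $J_X=J$, and for $i\in X$ we put
\[
  \lambda_i(X)=\min_{t\in J}g_i^\sigma(t),\qquad
  c_i(X)=11\lambda_i(X)+\eta .
\]
The \emph{representative} $k(X)$ is a member with the least value of
$\lambda_i(X)$.
\end{definition}

Each dyadic interval carries at most five groups of each sign.

\subsection{Agreement Within a Group}

The next lemma is the core of the construction. The error it allows for a member
depends only on that member's own minimum over the interval.

\begin{lemma}[Agreement with the representative]\label{lem:agree}
Let $X=(\sigma,J,o)$ be a group, let $i\in X$, and let $k=k(X)$. Then
\[
  \bigl|f_i^\sigma(t)-f_k^\sigma(t)\bigr|\le c_i(X)\qquad\text{for all }t\in J.
\]
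\end{lemma}

\begin{proof}
We omit $\sigma$ and write $\lambda=\lambda_i(X)$, so that
$\lambda_k(X)\le\lambda$. By Lemma~\ref{lem:basic}(iii), it suffices to bound
$|g_i-g_k|$.

If $o=0$, then $J$ is a leaf. Each of $g_i$ and $g_k$ varies on $J$ by at most
$2D\cdot2^{1-L}\le\eta$. Both therefore take values in $[0,\lambda+\eta]$ on $J$,
and we are done.

Suppose that $o\ne0$. Put $h=|J|$ and $J'=J-oh$. The distance between a point of
$J$ and a point of $J'$ lies in $[h,4h]$.

\step{Three places where each function is small.}
Let $\alpha_i$, $I_i$, and $\beta_i$ be the values of $\alpha$, $I$, and $\beta$
when $J$ is kept for $g_i$. Then $\beta_i\in J'$ and $J\cup J'\subseteq I_i$. The
point $\alpha_i$ has distance at least $|I_i|\ge4h$ from $I_i$. Since the anchors
are minimizers,
\[
  g_i(\alpha_i)\le g_i(\beta_i)\le\min_Jg_i=\lambda .
\]
Thus $g_i\le\lambda$ at a point of $J$, at a point of $J'$, and at a point
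$\alpha_i$ whose distance from the convex hull of $J\cup J'$ is at least $4h$. The
same is true of $g_k$, with a point $\alpha_k$ of its own.

\step{Two approximate roots.}
Let $q(t)=(1+t^2)(g_i(t)-g_k(t))$, a polynomial of degree at most two. Both
functions are nonnegative, so
\begin{equation}\label{eq:signs}
  g_i(t)\le\lambda\ \Longrightarrow\ q(t)\le2\lambda,
  \qquad
  g_k(t)\le\lambda\ \Longrightarrow\ q(t)\ge-2\lambda .
\end{equation}
Each of these cases occurs in $J$ and in $J'$. By continuity, there are $x\in J$
and $x'\in J'$ with $|q(x)|\le2\lambda$ and $|q(x')|\le2\lambda$. Write
\[
  q(t)=q_1(t)+\kappa(t-x)(t-x'),
\]
where $q_1$ is the affine function that agrees with $q$ at $x$ and $x'$. For every
$t$,
\begin{equation}\label{eq:linear}
  |q_1(t)|\le2\lambda\,\frac{|t-x|+|t-x'|}{|x-x'|}.
\end{equation}

\step{The leading coefficient.}
Put $y=|\alpha_i-x|$ and $y'=|\alpha_i-x'|$. Then $y,y'\ge4h$ and
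$(\alpha_i-x)(\alpha_i-x')=yy'$. By \eqref{eq:signs} and \eqref{eq:linear},
\[
  \kappa=\frac{q(\alpha_i)-q_1(\alpha_i)}{yy'}
  \le\frac{2\lambda}{yy'}+\frac{2\lambda}{h}\Bigl(\frac1y+\frac1{y'}\Bigr)
  \le\frac{9\lambda}{8h^2}.
\]
The same computation at $\alpha_k$ gives $\kappa\ge-9\lambda/(8h^2)$.

Now let $t\in J$. Then $|t-x|\le h\le|x-x'|$ and $|t-x'|\le2|x-x'|$, so
\eqref{eq:linear} gives $|q_1(t)|\le6\lambda$. Also $|(t-x)(t-x')|\le4h^2$.
Therefore
\[
  |g_i(t)-g_k(t)|\le|q(t)|\le6\lambda+\tfrac92\lambda\le11\lambda. \qedhere
\]
\end{proof}

\subsection{Computing the Groups}

The anchors and the values $\lambda_i(X)$ are determined by $O(nL^2)$ queries.
Each query asks for a minimizer of some $g_i^\sigma$ on a dyadic interval.

\begin{lemma}[Group construction time]\label{lem:groups}
All groups, their representatives, and the values $c_i(X)$ can be computed in
$O(nL^5)$ time.
\end{lemma}

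\begin{proof}
We treat the sign $+$, as the other sign is symmetric. Two distinct functions
$f_j^-$ meet at most twice. Their lower envelope therefore has at most $2n-1$
pieces and is computable in $O(n\log n)$ time~\cite{SA95}. Afterwards, any value
$g_i^+(t)$ is available in $O(\log n)$ time.

Consider a query interval $J$ of positive level; the root is handled through its
two halves. Let $O_J$ be the set of indices whose envelope pieces meet the interior
of $J$. Then $g_i^+=\min_{j\in O_J}F_{ij}$ on $J$. Let $K_J$ be the cone spanned by
$e(J)$. If $p_i-p_j\in K_J$, the minimum of $F_{ij}$ on $J$ is $s_{ij}$, and it is
attained in the direction of $p_i-p_j$. Otherwise the minimum is attained at an
endpoint of $J$. It thus suffices to evaluate $g_i^+$ at the two endpoints and to
find
\[
  \min\{s_{ij}:j\in O_J,\ p_j\in p_i-K_J\}.
\]

In coordinates along the two boundary rays of $K_J$, the condition
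$p_j\in p_i-K_J$ is a two-dimensional dominance condition. When $J$ is first
queried, we build a two-level range tree on $O_J$ and attach the structure of
Lemma~\ref{lem:farthest} to each canonical subset. This takes $O(|O_J|\log^3n)$
time, and each query takes $O(\log^3n)$ time.

On any one level, the sum of $|O_J|$ over the distinct queried intervals is at most
$2n$ plus the number of those intervals. Over all levels the sum is $O(nL^2)$. The
total time is $O(nL^2\log^3n)=O(nL^5)$. Sorting the kept cells forms the groups
within the same bound.
\end{proof}

\subsection{The Final Network}

\paragraph{Network construction.}
Create a vertex for every group and add the following arcs:
\begin{enumerate}[label=(\roman*)]
  \item $u_i\to X$ of cost $c_i(X)$, for every group $X$ of sign $+$ and every
  $i\in X$;
  \item $Y\to v_j$ of cost $c_j(Y)$, for every group $Y$ of sign $-$ and every
  $j\in Y$;
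  \item $X\to Y$ of cost $\min_{t\in J_X\cap J_Y}F_{k(X)k(Y)}(t)$, whenever $X$ has
  sign $+$, $Y$ has sign $-$, and one of $J_X,J_Y$ contains the other.
\end{enumerate}
These arcs serve one half of the circle. For the other half, create a second vertex
$\bar X$ for every group $X$. Add the mirror arcs $\bar X\to v_i$, $u_j\to\bar Y$,
and $\bar Y\to\bar X$, with the costs in (i), (ii), and (iii), respectively.

\begin{proof}[Proof of Theorem~\ref{thm:network}]
All costs are nonnegative, and every source--sink path has three arcs.

\step{Size and construction time.}
There are $O(nL^2)$ groups and memberships. Charge each arc of kind (iii) to an
endpoint with the smaller interval. That interval lies in at most $L+1$ dyadic
intervals, so a group is charged at most $5(L+1)$ times. This gives $O(nL^3)$ arcs.
Each is found by a dictionary lookup, and its cost is computed in constant time.
Lemma~\ref{lem:groups} then gives the time bound.

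\step{No path is too cheap.}
For $i\in X$, $j\in Y$, and $t\in J_X\cap J_Y$, Lemma~\ref{lem:agree} gives
\begin{equation}\label{eq:replace}
  \bigl|F_{ij}(t)-F_{k(X)k(Y)}(t)\bigr|\le c_i(X)+c_j(Y).
\end{equation}
Consider a path $u_i\to X\to Y\to v_j$, and let $t$ attain the cost of its middle
arc. By \eqref{eq:replace}, the path costs at least $F_{ij}(t)\ge s_{ij}$. Its
mirror image runs from $u_j$ to $v_i$ and has the same cost, and $s_{ji}=s_{ij}$.

\step{Every pair has a cheap path.}
By the mirror symmetry and Lemma~\ref{lem:basic}(i), we may assume that
$F_{ij}(t)=s_{ij}$ for some $t$. Fix a leaf containing $t$. It lies in a cell kept
for $g_i^+$ and in a cell kept for $g_j^-$. Let $X$ and $Y$ be the corresponding
groups. Their intervals share a leaf, so one contains the other, and the path
$u_i\to X\to Y\to v_j$ exists.

Both $g_i^+(t)$ and $g_j^-(t)$ are at most $F_{ij}(t)=s_{ij}$. Hence
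$c_i(X)+c_j(Y)\le22s_{ij}+2\eta$. By \eqref{eq:replace}, the path costs at most
\[
  s_{ij}+2\bigl(c_i(X)+c_j(Y)\bigr)\le45s_{ij}+4\eta. \qedhere
\]
\end{proof}

\section{The Flow Iteration}\label{sec:flow}

The network distorts the slacks by a constant factor, but it can be rebuilt
whenever the radii change. The distortion then affects only the rate of
convergence.

\begin{lemma}[One round]\label{lem:oneround}
Let $r$ be feasible, and let $\pi$ be a permutation with gap
$0<\Delta\le nD$. In $n^{1+o(1)}\log^{O(1)}(2nD/\Delta)$ time, one can compute a
feasible $r'$ and a permutation $\pi'$ whose gap is at most $\frac{89}{90}\Delta$.
\end{lemma}

\begin{proof}
Build the network of Theorem~\ref{thm:network} with $\eta=\Delta/(102n)$. For each
$i$, add a direct arc $u_i\to v_{\pi(i)}$ of cost $s_{i\pi(i)}$. Round every cost
up to a multiple of $\eta$, and then lower every cost above $2\Delta$ to $2\Delta$.
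In units of $\eta$, the costs are integers between $0$ and $204n$.
Lemma~\ref{lem:mcf} gives, within the stated time, an integral optimal flow of cost
$V$ and potentials $\varphi$. We express both in the original units.

\step{The new permutation.}
The direct arcs carry a feasible flow, so $V\le\Delta+n\eta<2\Delta$. The optimal
flow therefore uses no arc whose cost was lowered. Decompose it into $n$ paths of
at most three arcs, and let $\pi'$ map the source index of each path to its sink
index. Every such path from $u_i$ to $v_j$ costs at least $s_{ij}$. Hence
$s(\pi')\le V$.

\step{The new radii.}
Rounding adds at most $3\eta$ to a path, so Theorem~\ref{thm:network}(iii) gives
\[
  \varphi(v_j)-\varphi(u_i)\le45s_{ij}+7\eta\qquad\text{for all }i,j.
\]
Put $z_i=\varphi(v_i)-\varphi(u_i)$, so that $\sum_iz_i=V$. Adding the inequalities
for $(i,j)$ and $(j,i)$ gives $z_i+z_j\le90s_{ij}+14\eta$. Define
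\[
  r_i'=r_i-\frac{z_i-7\eta}{90}.
\]
The new slacks are $s'_{ij}=s_{ij}-(z_i+z_j-14\eta)/90\ge0$, so $r'$ is feasible.

\step{The new gap.}
Using $s(\pi')\le V\le\Delta+n\eta$, we obtain
\[
  s'(\pi')=s(\pi')-\frac{2V-14n\eta}{90}
  \le\frac{88V+14n\eta}{90}
  \le\frac{88\Delta+102n\eta}{90}
  =\frac{89}{90}\Delta. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $r_i=D/2$ for all $i$ and with the identity permutation. This vector is
feasible, and the gap is $nD$. Apply Lemma~\ref{lem:oneround} until the gap is at
most $\varepsilon D/3$. There are $O(\log(n/\varepsilon))$ rounds, and each takes
$n^{1+o(1)}\log^{O(1)}(2/\varepsilon)$ time.

Lemma~\ref{lem:round} now gives a perfect matching $M$ with
\[
  s(M)\le\frac{\varepsilon D}{2}\le\varepsilon\,\OPT\le\varepsilon\sum_ir_i .
\]
The theorem follows from \eqref{eq:gap}.
\end{proof}

\section{Conclusion}

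Maximum Euclidean matching in the plane can be solved to any inverse-polynomial
accuracy in deterministic almost-linear time. The problem has an exact dual in
terms of pairwise intersecting disks, and the slacks of any feasible dual solution
fit into a network of nearly linear size.

We do not obtain an exact almost-linear time algorithm for every real input. Two
matchings may have weights that agree to very many digits, and our running time
grows with the number of digits required. Removing this dependence remains open. So
does the problem in higher dimensions, where the min--max theorem can fail.

\appendix

\section{Exact Solutions for Random Inputs}\label{sec:random}

We show that a random input has no second matching close to the optimum. The
argument is a geometric form of the winner-gap bound of Beier and
V\"ocking~\cite{BV06}.

\begin{lemma}[Area of a hyperbolic strip]\label{lem:strip}
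Let $a,b\in[0,1]^2$ be at distance $d>0$, let $\tau\in\R$, and let $\delta>0$. The
points $x\in[0,1]^2$ with $\bigl|\|x-a\|-\|x-b\|-\tau\bigr|\le\delta$ form a set of
area $O(\sqrt{\delta/d})$.
\end{lemma}

\begin{proof}
Use elliptic coordinates $\mu\ge0$ and $\nu\in[0,2\pi)$, in which
$\|x-a\|+\|x-b\|=d\cosh\mu$ and $\|x-a\|-\|x-b\|=d\cos\nu$. The area element is at
most $\frac{d^2}{4}\cosh^2\mu\,\mathrm d\mu\,\mathrm d\nu$. In the unit square we
have $\mu\le\mu_0$, where $d\cosh\mu_0=3$. The integral over $\mu$ is at most
$\frac{d^2}{4}\cosh\mu_0\sinh\mu_0\le\frac94$. The value $\cos\nu$ is confined to an
interval of length $2\delta/d$, so $\nu$ lies in a set of measure
$O(\sqrt{\delta/d})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Let $0<\delta<1$, and apply Theorem~\ref{thm:main} with $\varepsilon=\delta/n$. Since
$\OPT\le n$, the output has weight at least $\OPT-\delta$. If it is not optimal, some
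index $i$ has a partner $j$ in the output and a different partner $k$ in an optimal
matching.

Let $W_{ij}$ be the maximum weight of a perfect matching of $[n]\setminus\{i,j\}$.
Both $d_{ij}+W_{ij}$ and $d_{ik}+W_{ik}$ lie in $[\OPT-\delta,\OPT]$. Hence
\begin{equation}\label{eq:tie}
  |d_{ij}-d_{ik}-(W_{ik}-W_{ij})|\le\delta .
\end{equation}

Fix distinct $i,j,k$. The event $d_{jk}<\sqrt\delta$ has probability at most
$\pi\phi\delta$. Otherwise, condition on all points except $p_i$. This determines
$W_{ij}$ and $W_{ik}$, so Lemma~\ref{lem:strip} bounds the probability of
\eqref{eq:tie} by $O(\phi\delta^{1/4})$. A union bound gives failure probability
$O(n^3\phi\delta^{1/4})$. This is at most $n^{-c}$ for a suitable $\delta=n^{-O(1)}$.
\end{proof}

\section{Exact Solutions for Integer Inputs}\label{sec:integer}

Assume that the points have integer coordinates and are in general position. In
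particular, $D\ge2$. Put $\gamma=1/(64D^8)$. For a feasible $r$, let $G$ be the
bipartite graph with an edge $u_iv_j$ whenever $i\ne j$ and $s_{ij}\le\gamma$.

\begin{lemma}[Planarity of the nearly tight graph]\label{lem:planar}
The graph $G$ is planar.
\end{lemma}

\begin{proof}
Assign to the edge $u_iv_j$ the point $\theta_{ij}=(p_i-p_j)/d_{ij}$ of the unit
circle.

\step{Distinct edges have distinct directions.}
Suppose that two different edges have $\theta_{ij}=\theta_{kl}=\theta$. By general
position, $p_l$ is not on the line through $p_i$ and $p_j$. By integrality, its
distance $h$ from that line is at least $1/D$. Regrouping the terms gives
\begin{align*}
  s_{ij}+s_{kl}
  &=\bigl(r_i+r_l-\ip{p_i-p_l}{\theta}\bigr)+\bigl(r_k+r_j-\ip{p_k-p_j}{\theta}\bigr)\\
  &\ge d_{il}-\ip{p_i-p_l}{\theta}
  \ \ge\ \frac{h^2}{2D}\ >\ 2\gamma,
\end{align*}
a contradiction. The cross product of two non-parallel integer vectors is at least
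one in absolute value. The points $\theta_{ij}$ are therefore pairwise at least
$\rho=D^{-2}$ apart. In a triangle inscribed in the unit circle, each altitude is
half the product of the two adjacent sides. Hence any three of these points form a
triangle whose altitudes, and thus whose width, are at least $\rho^2/2$.

\step{The direction sets do not interleave.}
Let $\Theta_i$ be the set of directions of the edges at $u_i$. Suppose that
$\theta_1,\theta_2,\theta_3,\theta_4$ occur in this cyclic order, with
$\theta_1,\theta_3\in\Theta_i$ and $\theta_2,\theta_4\in\Theta_k$ for some $k\ne i$.
Consider the affine function
\[
  q(x)=r_i-r_k-\ip{p_i-p_k}{x},
\]
whose gradient has norm at least one. For an edge $u_iv_j$,
\[
  q(\theta_{ij})=s_{ij}-\bigl(r_k+r_j-\ip{p_k-p_j}{\theta_{ij}}\bigr)\le\gamma .
\]
Thus $q(\theta_1),q(\theta_3)\le\gamma$, and symmetrically
$q(\theta_2),q(\theta_4)\ge-\gamma$.

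The chords $\theta_1\theta_3$ and $\theta_2\theta_4$ cross at a point $z$, and these
inequalities give $|q(z)|\le\gamma$. By the altitude bound, $z$ is at least
$\rho^2/2$ away from all four endpoints. On either chord, $z$ is therefore a convex
combination of the endpoints with both coefficients at least $\rho^2/4$. It follows
that $|q|\le8\gamma/\rho^2$ at all four endpoints. On the other hand, the width bound
shows that $q$ varies by at least $\rho^2/2$ among them. So $\gamma\ge\rho^4/32$,
contradicting the choice of $\gamma$.

\step{The drawing.}
The sets $\Theta_i$ have pairwise disjoint convex hulls. Inside the unit disk we can
thus draw disjoint stars that join each $u_i$ to the points of $\Theta_i$. The edges at
$v_j$ have direction set $-\Theta_j$, so the stars of the vertices $v_j$ can be drawn
in the same way in a second copy of the disk. Gluing the two disks along the circle
gives a drawing of $G$ on the sphere without crossings.
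\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integer}]
Run the iteration of Section~\ref{sec:flow} until the gap is at most $\gamma$. Since
$D=n^{O(1)}$, this takes $n^{1+o(1)}$ time.

Let $\pi^*$ be any permutation of maximum weight. If it had an odd cycle, it would have
two, and the strict exchange of Lemma~\ref{lem:exchange} would merge them into a longer
cycle. So all its cycles are even. By \eqref{eq:gap} we also have
$s(\pi^*)\le\gamma$. Hence $\pi^*$ is a perfect matching of $G$.

By Lemma~\ref{lem:planar}, $G$ has $O(n)$ edges. To list them, build a balanced binary
tree on $[n]$ with the structure of Lemma~\ref{lem:farthest} at every node. For each
$i$, descend only into subtrees that contain an index $j$ with $s_{ij}\le\gamma$. This
takes $O(n\log^2n)$ time in total.

Lipton and Tarjan~\cite{LT80} compute a maximum-weight matching of a planar graph in
$O(n^{3/2}\log n)$ time. Apply their algorithm to $G$ with weights $nD+d_{ij}$, which
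force the matching to be perfect. The result is a permutation $\pi^*$ of maximum
weight. Its cycles are even, so it splits into two perfect matchings of $[n]$, and the
heavier has weight at least $w(\pi^*)/2$. Every perfect matching $M$ defines a
permutation of weight $2w(M)$. Hence $w(\pi^*)/2\ge\OPT$, and the heavier matching is
optimal.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Avis83}
D.~Avis.
A survey of heuristics for the weighted matching problem.
\emph{Networks} 13, 1983.

\bibitem{BFJTWW03}
A.~Barvinok, S.~P. Fekete, D.~S. Johnson, A.~Tamir, G.~J. Woeginger, and R.~Woodroofe.
The geometric maximum traveling salesman problem.
\emph{J. ACM} 50, 2003.

\bibitem{BGH26}
P.~Baumann, O.~Goldschmidt, and D.~S. Hochbaum.
Solving large-scale maximum weight non-bipartite matching in Euclidean space.
arXiv:2611.37997, 2026.

\bibitem{BV06}
R.~Beier and B.~V\"ocking.
Typical properties of winners and losers in discrete optimization.
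\emph{SIAM J. Comput.} 35, 2006.

\bibitem{vdB23}
J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford.
A deterministic almost-linear time algorithm for minimum-cost flow.
In \emph{FOCS}, 2023.

\bibitem{CKL22}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva.
Maximum flow and minimum-cost flow in almost-linear time.
In \emph{FOCS}, 2022.

\bibitem{DP14}
R.~Duan and S.~Pettie.
Linear-time approximation for maximum weight matching.
\emph{J. ACM} 61, 2014.

\bibitem{DPS18}
R.~Duan, S.~Pettie, and H.-H. Su.
Scaling algorithms for weighted matching in general graphs.
\emph{ACM Trans. Algorithms} 14, 2018.

\bibitem{EGS86}
H.~Edelsbrunner, L.~J. Guibas, and J.~Stolfi.
Optimal point location in a monotone subdivision.
\emph{SIAM J. Comput.} 15, 1986.

\bibitem{Edmonds65}
J.~Edmonds.
Maximum matching and a polyhedron with $0,1$-vertices.
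\emph{J. Res. Nat. Bur. Standards} 69B, 1965.

\bibitem{FM00}
S.~P. Fekete and H.~Meijer.
On minimum stars and maximum matchings.
\emph{Discrete Comput. Geom.} 23, 2000.

\bibitem{FMRT02}
S.~P. Fekete, H.~Meijer, A.~Rohe, and W.~Tietze.
Solving a ``hard'' problem to approximate an ``easy'' one: heuristics for maximum matchings and maximum traveling salesman problems.
\emph{ACM J. Exp. Algorithmics} 7, 2002.

\bibitem{FHM65}
D.~R. Fulkerson, A.~J. Hoffman, and M.~H. McAndrew.
Some properties of graphs with multiple edges.
\emph{Canad. J. Math.} 17, 1965.

\bibitem{Gabow90}
H.~N. Gabow.
Data structures for weighted matching and nearest common ancestors with linking.
In \emph{SODA}, 1990.

\bibitem{GT91}
H.~N. Gabow and R.~E. Tarjan.
Faster scaling algorithms for general graph-matching problems.
\emph{J. ACM} 38, 1991.

\bibitem{LT80}
R.~J. Lipton and R.~E. Tarjan.
Applications of a planar separator theorem.
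\emph{SIAM J. Comput.} 9, 1980.

\bibitem{LPS97}
L.~Lov\'asz, J.~Pach, and M.~Szegedy.
On Conway's thrackle conjecture.
\emph{Discrete Comput. Geom.} 18, 1997.

\bibitem{Pinchasi08}
R.~Pinchasi.
Geometric graphs with no two parallel edges.
\emph{Combinatorica} 28, 2008.

\bibitem{Rap89}
D.~Rappaport.
Computing the furthest site Voronoi diagram for a set of discs.
In \emph{WADS}, 1989.

\bibitem{Sha13}
R.~Sharathkumar.
A sub-quadratic algorithm for bipartite matching of planar points with bounded integer coordinates.
In \emph{SoCG}, 2013.

\bibitem{SA95}
M.~Sharir and P.~K. Agarwal.
\emph{Davenport--Schinzel Sequences and Their Geometric Applications}.
Cambridge University Press, 1995.

\bibitem{Sherman17}
J.~Sherman.
Generalized preconditioning and undirected minimum-cost flow.
In \emph{SODA}, 2017.

\bibitem{SA26}
R.~Stan\v{e}k and R.~Arustamyan.
A new $O(n\log n)$ approach for the Euclidean maximum weight matching problem.
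arXiv:2609.07501, 2026.

\bibitem{TM98}
A.~Tamir and J.~S.~B. Mitchell.
A maximum $b$-matching problem arising from median location models with application to the roommates problem.
\emph{Math. Programming} 80, 1998.

\bibitem{Valtr98}
P.~Valtr.
On geometric graphs with no $k$ pairwise parallel edges.
\emph{Discrete Comput. Geom.} 19, 1998.

\bibitem{Var98}
K.~R. Varadarajan.
A divide-and-conquer algorithm for min-cost perfect matching in the plane.
In \emph{FOCS}, 1998.

\bibitem{Zuzic23}
G.~Zuzic.
A simple boosting framework for transshipment.
In \emph{ESA}, 2023.

\end{thebibliography}

\end{document}
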